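\documentclass[11pt,oneside]{amsart}

\title{Quartic fourfolds and the integral Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[marginratio={1:1, 1:1}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mZ}{\mathcal{Z}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\spe}{sp}
\newcommand{\prim}{\mathrm{pr}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\BM}{\mathrm{BM}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
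\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We show that the integral Hodge conjecture, which holds for all smooth cubic fourfolds, fails for some smooth quartic fourfolds. The non-algebraic classes are detected by a degeneration in which an Artin--Mumford double solid appears.
\end{abstract}

\maketitle

An integral Hodge class on a smooth complex projective variety $X$ is an element of $\HH^{2k}(X,\Z)$ of type $(k,k)$. One says that $X$ satisfies the integral Hodge conjecture if every such element is the class of an algebraic cycle. This fails in general \cite{AH}, even for hypersurfaces of large degree in $\PP^4$ \cite{Kollar}. When $X$ is rationally connected, the failure in degree four is a stable birational invariant: Colliot-Th\'el\`ene and Voisin \cite{CTV} identified the group $Z^4(X)$ of integral Hodge classes modulo algebraic classes with the unramified cohomology group $\HH^3_{\nr}(X,\Q/\Z)$. Schreieder \cite{Schreieder} showed that this group can be non-zero for unirational fourfolds.

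\medskip
Here we consider hypersurfaces of low degree in $\PP^5$. Voisin \cite{VoisinAspects} proved the integral Hodge conjecture for all smooth cubic fourfolds. For quartic fourfolds, the conjecture holds with rational coefficients by Conte and Murre \cite{ConteMurre}. It holds integrally for the very general quartic and for the Fermat quartic \cite{AMV}. To our knowledge, it has remained open whether Voisin's theorem extends to all smooth quartics. Our main result is that it does not.

\begin{maintheorem}[see Thm.~\ref{main}]\label{thmA}
There exist a smooth quartic hypersurface $X\subset\PP^5$ and an integral Hodge class $\gamma\in\HH^4(X,\Z)$ such that no odd multiple of $\gamma$ is algebraic.
\end{maintheorem}

So four is the smallest degree of a smooth hypersurface in $\PP^5$ that violates the integral Hodge conjecture. It follows that a smooth quartic fourfold can have $\HH^3_{\nr}(X,\Z/2\Z)\neq 0$. This happens for the very general member of a family with at least $69$ moduli, out of the $90$ moduli of all quartic fourfolds (Corollary~\ref{unramified}). The examples also propagate to higher dimensions.

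\begin{maintheorem}[see Cor.~\ref{higher}]\label{thmB}
For every $k\geq 2$, there is a smooth quartic hypersurface of dimension $2k$ for which the integral Hodge conjecture fails in degree $2k$.
\end{maintheorem}

Our fourfolds have equations $f(x)=g(y)$, where $f$ is a form in four variables and $g$ is a binary form. We let $g$ degenerate to $y_1^2y_2^2$ and, at the same time, $f$ to a quartic with ten nodes. The limit contains the affine cone over the double solid $w^2=f(x)$. For the nodal quartics of Artin and Mumford \cite{AM}, the third homology of this double solid has an element of order two. We write down an integral class on the smooth fibres whose limit detects this element, which no algebraic class can do. We then choose the speeds of the two degenerations so that the class is a Hodge class. An automorphism of order five reduces this last step to three equations.

\smallskip
Several ingredients have appeared before. Voisin \cite{VoisinUnirational} specialized smooth double solids to those of Artin and Mumford, and Nicaise and Ottem \cite{NO} used degenerations of quartics with the monomial $y_1^2y_2^2$, in both cases to prove stable irrationality. Our obstruction is a version of the one used by Benoist and Ottem \cite{BO} and by Colliot-Th\'el\`ene \cite{CT}, following Gabber, for the product of a very general elliptic curve with a variety that has torsion in its cohomology. In our situation, the torsion exists only in the limit. The description of the homology of $f(x)=g(y)$ is in the spirit of \cite{SK}.

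\subsection{Notation}
\begin{itemize}[leftmargin=12pt]
\item We work over $\C$. Homology has integral coefficients unless stated otherwise. On a smooth projective variety we identify homology and cohomology by Poincar\'e duality.
\item $W\subset\C^5$ is the hyperplane $\sum x_i=0$, where the coordinates are indexed by $\Z/5\Z$.
\item $G=\Z/5\Z$ acts on $W$ by cyclic permutations. Each non-trivial character of $G$ occurs once in $W$, and the trivial character does not occur.
\item $V$ is the seven-dimensional space of $G$-invariant quartic forms on $W$.
\item For $0\neq f\in V$, we set
\begin{align*}
S_f&:=\{f(x)=0\}\subset\PP(W),\\
Z_f&:=\{w^2=f(x)\}\subset\PP(1,1,1,1,2),\\
F_f&:=\{f(x)=1\}\subset W.
\end{align*}
We call $f$ \emph{smooth} if $S_f$ is smooth.
\item $g_t:=(y_2^2-t^2y_1^2)(y_1^2-t^2y_2^2)$, and $X_{f,t}:=\{f(x)=g_t(y)\}\subset\PP(W\oplus\C^2)=\PP^5$. This quartic is smooth if $f$ is smooth and $0<|t|<1$. The group $G$ acts on it through $W$.
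\end{itemize}

\begin{remark}\label{spec}
Let $\mY\to\C^n$ be a projective morphism with fibres $Y_b$. If $N$ is a small enough ball around a point $b_0$, the inclusion $Y_{b_0}\subset\mY|_N$ is a homotopy equivalence (see e.g.\ \cite{Durfee}). For $b\in N$, we call
\[\spe\colon\HH_*(Y_b)\to\HH_*(\mY|_N)\cong\HH_*(Y_{b_0})\]
the \emph{specialization map}.
\end{remark}

\section{Quartic double solids}

\subsection{The Milnor fibre}
Let $f\in V$ be smooth. Then $S_f$ is a K3 surface, which we also view as the ramification divisor of $Z_f\to\PP(W)$. The threefold $Z_f$ has Hodge numbers $h^{3,0}=0$ and $h^{2,1}=10$ \cite{Clemens}. The affine variety $F_f$ is the Milnor fibre of $f$, so it is homotopy equivalent to a bouquet of $3$-spheres \cite{Milnor}. The map
\[\pi\colon F_f\to Z_f,\quad a\mapsto[a:1]\]
identifies $F_f/\pm1$ with $Z_f\setminus S_f$. Let $T$ be the automorphism $a\mapsto \ii a$ of $F_f$. It gives a decomposition of mixed Hodge structures
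\[\HH_3(F_f,\Q)=H_+\oplus H_-\oplus H_{\ii}\]
into the kernels of $T-1$, $T+1$ and $T^2+1$.

\begin{lemma}\label{milnor}
Let $f\in V$ be smooth.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There is an isomorphism of Hodge structures $\theta\colon\HH_2(S_f,\Q)_{\prim}(1)\to H_+$, compatible with $G$ and with parallel transport.
\item The map $\pi_*\colon\HH_3(F_f,\Q)\to\HH_3(Z_f,\Q)$ vanishes on $H_+\oplus H_{\ii}$ and restricts to an isomorphism of Hodge structures $H_-\cong\HH_3(Z_f,\Q)$.
\item The map $\pi_*\colon\HH_3(F_f,\Z)\to\HH_3(Z_f,\Z)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $F_f/T=\PP(W)\setminus S_f$, so (i) follows from the Gysin sequence of $S_f\subset\PP(W)$. The Gysin sequence of $S_f\subset Z_f$ reads
\begin{equation}\label{gysin}
\HH_2(S_f)\to\HH_3(Z_f\setminus S_f)\to\HH_3(Z_f)\to\HH_1(S_f)=0,
\end{equation}
where the first map sends a class to the tube over it. With rational coefficients, the second term is $H_+\oplus H_-$, and $T$ induces the covering involution of $Z_f$. This involution acts trivially on $\HH_2(S_f)$ and by $-1$ on $\HH_3(Z_f,\Q)$, which proves (ii).

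Since $F_f$ is $2$-connected, the Cartan--Leray spectral sequence gives an exact sequence
\[\HH_3(F_f)\to\HH_3(Z_f\setminus S_f)\to\HH_3(\R\PP^{\infty})=\Z/2\Z,\]
where the second map is induced by the classifying map of the double cover. By \eqref{gysin}, it suffices for (iii) to find a tube with non-zero image in $\Z/2\Z$. The hyperplane class of $S_f$ is primitive and $S_f$ is simply connected, so there is a map $S^2\to S_f$ on which the hyperplane class has degree one. The normal bundle of $S_f$ in $Z_f$ is $\mathcal{O}(2)$. Hence, the tube over this sphere is a circle bundle with Euler number two, that is, a copy of $\R\PP^3$. The double cover is non-trivial on a small loop around $S_f$, so it restricts to $S^3\to\R\PP^3$. Thus, the tube maps to the generator of $\HH_3(\R\PP^\infty)$.
\end{proof}

\subsection{A symmetroid with an automorphism of order five}\label{symmetroid}
For $x\in W$, let $Q_x$ be the restriction of the quadratic form $\sum x_iu_i^2$ to the hyperplane $\sum u_i=0$ in $\C^5$. Its determinant is, up to a constant,
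\[f_0:=\sum_i\prod_{j\neq i}x_j\in V.\]
The surface $S_{f_0}$ is the Hessian of the Clebsch cubic.

\begin{lemma}\label{nodes}
The singular points of $S_{f_0}$ are the ten points at which three coordinates vanish. Near each of them there are analytic coordinates $a,b,c$ on $\PP(W)$ in which the family $Q_x$ is equivalent to
\begin{equation}\label{localform}
u_1u_2+au_3^2+2bu_3u_4+cu_4^2.
\end{equation}
In particular, these points are nodes. They impose independent conditions on quadrics.
\end{lemma}
\begin{proof}
At a singular point, the five partial derivatives of $\sum_i\prod_{j\neq i}x_j$ are equal. If no coordinate vanishes, this forces all $x_i^2$ to be equal, which contradicts $\sum x_i=0$. If exactly one coordinate vanishes, then $f_0\neq0$. If exactly two vanish, then two of the derivatives are non-zero and the other three are zero.

Now consider the point $x_1=x_2=x_3=0$. There $Q_x$ has rank two, with kernel $u_4=u_5=0$. Splitting off the non-degenerate part leaves a binary form, which equals $x_1u_1^2+x_2u_2^2+x_3u_3^2$ on the plane $u_1+u_2+u_3=0$, up to terms of higher order in $x_1,x_2,x_3$. As $u_1^2,u_2^2,u_3^2$ form a basis of the quadratic forms on this plane, the three coefficients of the binary form are local coordinates. Finally, for $i\neq j$, the quadric $x_ix_j$ is non-zero at exactly one node, and every node arises in this way.
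\end{proof}

Denote the nodes by $p_1,\dots,p_{10}$. They form two free $G$-orbits, and we write $j(i)\in\{1,2\}$ for the orbit of $p_i$. Choose one node in each orbit and an affine chart around it. A form $f\in V$ close to $f_0$ has a unique critical point near this node. Let $s_1(f)$ and $s_2(f)$ be the two critical values. Their differentials at $f_0$ are given by evaluation at the two nodes. They are linearly independent, because each of the invariant quartics $(\sum x_ix_{i+1})^2$ and $(\sum x_ix_{i+2})^2$ vanishes on a different one of the two orbits and not on the other. So there is a polydisc $B\subset V$ centred at $f_0$ with coordinates
\[(s_1,s_2,v),\qquad v\in\C^5,\]
such that $f\in B$ is smooth if and only if $s_1s_2\neq0$.

\medskip
By the Morse lemma with parameters, the family $Z_f$ has the form $w^2=z_1^2+z_2^2+z_3^2+s_{j(i)}$ near $p_i$. For smooth $f\in B$, we obtain ten disjoint vanishing spheres in $Z_f$, with classes
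\[\delta_1,\dots,\delta_{10}\in\HH_3(Z_f).\]
We orient them so that $G$ permutes the $\delta_i$. These classes are invariant under the monodromy over $B$. If $f_1\in B$ satisfies $s_1=s_2=0$, then $Z_{f_1}$ is obtained topologically from $Z_f$ by collapsing the ten spheres. Hence,
\begin{equation}\label{kernel}
\ker\big(\spe\colon\HH_3(Z_f)\to\HH_3(Z_{f_1})\big)=\Z\delta_1+\dots+\Z\delta_{10}.
\end{equation}
The following is a form of the result of Artin and Mumford \cite{AM}. We include a proof, since $f_0$ is not a general symmetroid.

\begin{proposition}\label{even}
The classes $\delta_1,\dots,\delta_{10}$ are linearly independent in $\HH_3(Z_f,\Q)$, and their sum is divisible by two in $\HH_3(Z_f,\Z)$.
\end{proposition}
\begin{proof}
The number of independent relations between the vanishing cycles of a nodal quartic double solid is the failure of the nodes to impose independent conditions on quadrics \cite[\S3]{Clemens}. So the first claim follows from Lemma~\ref{nodes}.

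The smooth locus $Z^{\circ}$ of $Z_{f_0}$ parametrizes the quadric surfaces $Q_x=0$ of rank at least three together with a ruling. The lines of the ruling form a $\PP^1$-bundle over $Z^{\circ}$. Let $\beta\in\HH^2(Z^{\circ},\Z/2\Z)$ be its second Stiefel--Whitney class. We claim that $\beta$ is non-zero on the link of every node.

In the coordinates of \eqref{localform}, and after rescaling $w$, the threefold $Z_{f_0}$ is the cone $w^2=b^2-ac$. Away from the vertex we can write
\[\begin{pmatrix}a&b+w\\ b-w&c\end{pmatrix}=\ell\otimes\ell',\]
where $\ell$ and $\ell'$ are non-zero linear forms in $u_3,u_4$, unique up to $(\ell,\ell')\mapsto(\lambda\ell,\lambda^{-1}\ell')$. The quadric becomes $u_1u_2+\ell\ell'=0$. Up to changing the sign of $w$, the lines of the chosen ruling are
\[\mu u_1=\nu\ell,\quad \nu u_2=-\mu\ell',\qquad[\mu:\nu]\in\PP^1.\]
So over the punctured cone, our bundle is $\PP(\mathcal{O}\oplus\mathcal{N})$, where $\mathcal{N}$ is the line bundle associated to the $\C^*$-torsor of pairs $(\ell,\ell')$. The total space $(\C^2\setminus0)^2$ of this torsor is $2$-connected. Therefore $c_1(\mathcal{N})$ generates the second cohomology of the link $S^2\times S^3$. Its reduction modulo two is $\beta$, which proves the claim.

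Now $Z^{\circ}$ is homeomorphic to the complement of the vanishing spheres in $Z_f$. In the Gysin sequence
\[\HH^2(Z^{\circ},\Z/2\Z)\to(\Z/2\Z)^{10}\to\HH_3(Z_f,\Z/2\Z),\]
the first map is evaluation on the normal $2$-spheres, and the second sends the $i$-th basis vector to $\delta_i$. By the claim, $\beta$ maps to $(1,\dots,1)$. Hence, $\sum\delta_i$ is zero modulo two.
\end{proof}

\subsection{Periods}\label{periods}
Let $P\to B$ be the covering by a polydisc with coordinates $(r_1,r_2,v)$ given by $s_j=r_j^2$. Let $P^*\subset P$ be the locus $r_1r_2\neq0$. Its universal cover $\widetilde{P}$ has coordinates $(\log r_1,\log r_2,v)$. We identify the homology groups of the fibres over $\widetilde{P}$ by parallel transport.

By Proposition~\ref{even}, the $\delta_i$ span a Lagrangian subspace of $\HH_3(Z_f,\Q)$. The Hodge--Riemann relations then show that there is a unique basis $\eta_1,\dots,\eta_{10}$ of $\HH^{2,1}(Z_f)$ for which $\big(\int_{\delta_k}\eta_i\big)_{k,i}$ is the identity matrix.

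\begin{lemma}\label{asymptotics}
There is a sign $\epsilon=\pm1$ with the following property. Let $a\in\HH_3(Z_f,\Q)$ be a $G$-invariant class such that $a\cdot\delta_i=n$ for all $i$. Then there are holomorphic functions $h_1,h_2$ on $P$ such that on $\widetilde{P}$,
\[\pi\ii\int_a\eta_i=\epsilon n\log r_{j(i)}+h_{j(i)}\qquad(1\leq i\leq10).\]
\end{lemma}
\begin{proof}
Complete the $\delta_i$ to a rational symplectic basis by classes $a_1,\dots,a_{10}$. The matrix $M=\big(\int_{a_k}\eta_i\big)$ is symmetric with definite imaginary part. By the Picard--Lefschetz formula, a loop around $s_j=0$ adds a fixed sign $\epsilon$ to the entries $M_{ii}$ with $j(i)=j$, and does not change the other entries. So for $u\in\Z^{10}$, one of the two functions $\exp(\pm2\pi\ii\, u^tMu)$ is bounded, single-valued and nowhere zero on $B\setminus\{s_1s_2=0\}$. It is therefore a monomial in $s_1,s_2$ times a unit on $B$. It follows that $M$ is the sum of a holomorphic matrix on $B$ and the diagonal matrix with entries $\tfrac{\epsilon}{2\pi\ii}\log s_{j(i)}$.

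The class $a$ differs from $n\sum a_k$ by a combination of the $\delta_k$. This gives the formula, with a holomorphic function depending on $i$. As $G$ fixes $a$ and permutes the $\eta_i$, the function only depends on $j(i)$.
\end{proof}

We turn to the K3 surfaces. Over $P$, the family $S_f$ has a simultaneous resolution \cite{Atiyah}. Hence,
\[\Lambda_{\Q}:=\HH_2(S_f,\Q)_{\prim}^G\]
is a constant local system on $P^*$, and the class of the residue $2$-form $\omega_f$ extends to a nowhere zero holomorphic function on $P$. It takes values in $\Lambda_{\C}$, because $G$ acts on $W$ with determinant one. For $\kappa\in\Lambda_{\R}$, we obtain a holomorphic function $\varphi_{\kappa}:=\int_{\kappa}\omega_f$ on $P$. The next lemma is an instance of Green's density argument (see \cite[\S5.3.4]{VoisinBook}).

\begin{lemma}\label{NL}
Let $\Lambda\subset\Lambda_{\Q}$ be a lattice of full rank and let $\kappa_0\in\Lambda_{\Q}$. There exist $\kappa\in\kappa_0+\Lambda$ and a point $(0,0,v_1)\in P$ at which $\varphi_{\kappa}$ vanishes, but its derivative with respect to one of the coordinates $v$ does not.
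\end{lemma}
\begin{proof}
First, the period map is not constant on $\Sigma:=\{r_1=r_2=0\}$. Otherwise, by the local Torelli theorem \cite[Ch.~6]{LecturesOnK3}, a neighbourhood of $f_0$ in $\Sigma$ would lie in the orbit $\GL(W)\cdot f_0$. Its tangent space would then be contained in
\[(\mathfrak{gl}(W)\cdot f_0)^G=\mathfrak{gl}(W)^G\cdot f_0.\]
This space has dimension at most four, whereas $\dim\Sigma=5$.

So there are a point of $\Sigma$ and a coordinate direction for which the derivative $\omega'$ of $\omega=\omega_f$ is not a multiple of $\omega$. Since $(\omega,\omega)=(\omega,\omega')=0$ and $(\omega,\bar{\omega})>0$, the vector $\omega'$ does not lie in $\C\omega+\C\bar{\omega}$. Thus, there is a class $x\in\Lambda_{\R}$ with $\int_x\omega=0$ and $\int_x\omega'\neq0$. This means that $\varphi_x$ has a simple zero on the corresponding coordinate disc. By Rouch\'e's theorem, the same holds for all classes close to $x$, and hence for their positive multiples. These form an open cone in $\Lambda_{\R}$, which meets $\kappa_0+\Lambda$.
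\end{proof}

\section{Homology classes on quartic fourfolds}
We will associate to two classes in $\HH_3(F_f)$ a class in $\HH_4(X_{f,t})$. We then give a condition for it to be a Hodge class, and a condition for its limit to be non-algebraic.

\subsection{Construction}
Let $f\in V$ be smooth and let $t\in[0,\tfrac12]$. Denote by $C_t\subset\PP^2$ the curve $z^4=g_t(y)$, and by $R_t\subset C_t$ the finite set $z=0$. Consider the morphism
\[J\colon F_f\times C_t\to X_{f,t},\quad(a,[y:z])\mapsto[za:y].\]
It contracts $F_f\times\{c\}$ to a point for each $c\in R_t$. Writing $T$ also for the automorphism $z\mapsto\ii z$ of $C_t$, we have
\begin{equation}\label{balance}
J(Ta,c)=J(a,Tc).
\end{equation}
Define two paths $e_0,e_1\colon[0,1]\to C_t$ by
\begin{align*}
e_0(\lambda)&=\big[\,y:g_t(y)^{1/4}\,\big],& y&=(1-\lambda)(1,t)+\lambda(t,1),\\
e_1(\lambda)&=\big[\,y:\exp(\tfrac{\pi\ii}{4})\,|g_t(y)|^{1/4}\,\big],& y&=(1,(2\lambda-1)t).
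\end{align*}
Note that $g_t\geq0$ on the first segment and $g_t\leq0$ on the second. Both paths have their endpoints in $R_t$. So $(a,\lambda)\mapsto J(a,e_k(\lambda))$ is a map from the suspension of $F_f$ to $X_{f,t}$. It depends continuously on $t\in[0,\tfrac12]$ and induces a $G$-equivariant homomorphism
\[J_k\colon\HH_3(F_f)\to\HH_4(X_{f,t}).\]

\begin{definition}
For $A_0,A_1\in\HH_3(F_f)$, we set $\gamma_t(A_0,A_1):=J_0(A_0)+J_1(A_1)\in\HH_4(X_{f,t})$.
\end{definition}

\subsection{A criterion for Hodge classes}
Assume $t>0$. Then $E_t:=C_t/T^2$ is an elliptic curve, with holomorphic form $\alpha=(y_1dy_2-y_2dy_1)/z^2$. In terms of the complete elliptic integrals $K$ and $K'$ of modulus $t^2$, we have $\int_{e_0}\alpha=K'$ and $\int_{e_1}\alpha=-2\ii K$. Put
\[\tau(t):=\int_{e_0}\alpha\Big/\int_{e_1}\alpha=\frac{\ii K'}{2K}.\]
Then $\exp(2\pi\ii\tau)=\exp(-\pi K'/K)$ is the elliptic nome, a convergent power series in $t$ with leading term $t^4/16$. So for small $t>0$,
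\begin{equation}\label{tau}
\pi\ii\,\tau(t)=2\log t+h_0(t),
\end{equation}
where $h_0$ is holomorphic near $0$.

\begin{proposition}\label{hodge}
Let $A_0,A_1\in\HH_3(F_f)$ be $G$-invariant, with $A_1\in H_-$. Write $\theta(\kappa)$ for the component of $A_0$ in $H_+$. Assume that
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\int_{\kappa}\omega_f=0$;
\item $\tau(t)\int_{\pi_*A_0}\eta+\int_{\pi_*A_1}\eta=0$ for all $\eta\in\HH^{2,1}(Z_f)$.
\end{enumerate}
Then $\gamma_t(A_0,A_1)$ is a Hodge class on $X_{f,t}$.
\end{proposition}
\begin{proof}
We use rational coefficients and write $X=X_{f,t}$. As $J(F_f\times R_t)$ is finite, $J$ induces a morphism of mixed Hodge structures
\[J_*\colon\HH_3(F_f)\otimes\HH_1(C_t,R_t)\to\HH_4(X),\]
and $J_k(A)=J_*(A\otimes e_k)$. By \eqref{balance}, if $A\in H_{\pm}$, we may replace $e_k$ in this formula by its component $e_k^{\pm}$ in the $(\pm1)$-eigenspace of $T$. Decompose $A_0=\theta(\kappa)+A_0^-+A_0^{\ii}$. Then
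\[\gamma_t(A_0,A_1)=J_*\big(\theta(\kappa)\otimes e_0^+\big)+J_*\big(A_0^-\otimes e_0^-+A_1\otimes e_1^-\big)+J_0(A_0^{\ii}).\]
We show that each of the three terms is a Hodge class.

\medskip
The $T$-invariant part of $\HH_1(C_t,R_t)$ is $\HH_1(\PP^1,R_t)$, which is of type $(0,0)$. By (i) and Lemma~\ref{milnor}, the class $\theta(\kappa)$ is of type $(-2,-2)$. This settles the first term.

\medskip
The $(-1)$-eigenspace of $\HH_1(C_t,R_t)$ is $\HH_1(E_t)$, and the period of $\alpha$ on $e_k^-$ is $\int_{e_k}\alpha$. So by Lemma~\ref{milnor}, the second term is the image of
\[\pi_*A_0\otimes e_0^-+\pi_*A_1\otimes e_1^-\in\HH_3(Z_f)\otimes\HH_1(E_t)\]
under a morphism of Hodge structures. As $h^{3,0}(Z_f)=0$, this tensor is a Hodge class if and only if it vanishes on $\HH^{2,1}(Z_f)\otimes\alpha$. That is condition (ii).

\medskip
The third term is $G$-invariant. It is also anti-invariant under $\iota\colon[x:y]\mapsto[-x:y]$, because $\iota_*\circ J_0=J_0\circ T^2$. We have $\HH^{4,0}(X)=0$, and by \cite{Griffiths}, the space $\HH^{3,1}(X)$ consists of the residues of the forms $q\,\Omega/(f-g_t)^2$, where $q$ is a quadric and $\Omega$ is the standard generator of $\omega_{\PP^5}(6)$. Both $G$ and $\iota$ preserve $\Omega$ and $f-g_t$. So the $\iota$-anti-invariant part of $\HH^{3,1}(X)$ is given by the quadrics that are bilinear in $x$ and $y$. As a representation of $G$, it is a sum of two copies of $W^*$, and so it has no invariants. Hence, the third term vanishes on $\HH^{3,1}(X)$.
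\end{proof}

\subsection{An obstruction to algebraicity}
Now let $f\in V$ be any non-zero form, and consider
\[X_{f,0}=\{f(x)=y_1^2y_2^2\}.\]
Setting $y_1=1$ and $w=y_2$ identifies the open set $y_1\neq0$ with the affine cone $w^2=f(x)$. Let $o$ be its vertex, and let $U$ be the punctured cone. Then $U\to Z_f$ is a principal $\C^*$-bundle. The Mayer--Vietoris sequence for the cover of $X_{f,0}$ by the cone and the complement of $o$ gives a homomorphism
\[\rho\colon\HH_4(X_{f,0})\to\HH_3(U)\to\HH_3(Z_f).\]

\begin{lemma}\label{rhoalg}
The map $\rho$ vanishes on the classes of algebraic cycles.
\end{lemma}
\begin{proof}
Write $U\cong L\times\R$, where $L\to Z_f$ is a circle bundle. Up to sign, the Mayer--Vietoris map is the restriction to Borel--Moore homology,
\[\HH_4(X_{f,0})\to\HH_4^{\BM}(U)\cong\HH_3(L).\]
This restriction is compatible with cycle classes \cite[\S19.1]{Fulton}. Since $U$ is open in a line bundle over $Z_f$, the pullback $\CH_1(Z_f)\to\CH_2(U)$ is surjective \cite[Prop.~1.8, 1.9]{Fulton}. The pullback of a curve $D\subset Z_f$ corresponds to the class of $L|_D$ in $\HH_3(L)$. Its image in $\HH_3(Z_f)$ comes from $\HH_3(D)=0$.
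\end{proof}

\begin{proposition}\label{obstruction}
Let $0\neq f_1\in V$. Let $f\in V$ be smooth and close enough to $f_1$, and let $t>0$ be small enough. If $A_0,A_1\in\HH_3(F_f)$ and $\spe(\pi_*A_0)\in\HH_3(Z_{f_1})$ is non-zero, then
\[\spe\big(\gamma_t(A_0,A_1)\big)\in\HH_4(X_{f_1,0})\]
is not the class of an algebraic cycle.
\end{proposition}
\begin{proof}
The maps defining $J_0$ and $J_1$ are continuous in $t$, including at $t=0$. So $\gamma_t(A_0,A_1)$ and $\gamma_0(A_0,A_1)\in\HH_4(X_{f,0})$ have the same specialization.

For $t=0$, the path $e_1$ is constant, so $J_1=0$. Along $e_0$ we have $z^2=y_1y_2$. The point $J(a,e_0(\lambda))$ equals $o$ for $\lambda=0$ and lies outside the cone for $\lambda=1$. For $0<\lambda<1$, it is the point $(x,w)=(ca,c^2)$ of $U$, with $c=z/y_1$, and this point lies over $\pi(a)\in Z_f$. Comparing with the Mayer--Vietoris sequence of the suspension of $F_f$, we find
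\[\rho\big(\gamma_0(A_0,A_1)\big)=\pm\pi_*A_0.\]

Finally, let $\mX'$ and $\mZ$ be the total spaces of the families $X_{f,0}$ and $Z_f$ over a small ball around $f_1$. The definition of $\rho$ applies to these families and gives a map $\HH_4(\mX')\to\HH_3(\mZ)$, compatible with the inclusions of the fibres. Hence, $\rho$ commutes with specialization, and
\[\rho\big(\spe(\gamma_t(A_0,A_1))\big)=\pm\spe(\pi_*A_0)\neq0.\]
We conclude by Lemma~\ref{rhoalg}.
\end{proof}

\section{Non-algebraic Hodge classes}

\subsection{Existence}
We can now prove a precise version of Theorem~\ref{thmA}.

\begin{theorem}\label{main}
There exist a holomorphic arc $\xi\mapsto(f(\xi),t(\xi))\in V\times\C$, defined for $|\xi|<\varepsilon$, and integral Hodge classes
\[\gamma(\xi)\in\HH^4(X_{f(\xi),t(\xi)},\Z),\qquad\xi\in(0,\varepsilon),\]
on smooth quartic fourfolds, such that for all but countably many $\xi\in(0,\varepsilon)$, no odd multiple of $\gamma(\xi)$ is algebraic.
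\end{theorem}

The proof has three steps. We use the notation of Section~\ref{periods}, and all homology classes are transported over $\widetilde{P}$.

\subsubsection{Choice of the classes}
By Proposition~\ref{even}, there is a class $b\in\HH_3(Z_f)$ with $2b=\sum\delta_i$. By Lemma~\ref{milnor}(iii), it has a lift to $\HH_3(F_f)$. Let $A_0$ be the sum of the five $G$-translates of such a lift. Then $A_0$ is integral and $G$-invariant, and
\begin{equation}\label{A0}
\pi_*A_0=\tfrac52(\delta_1+\dots+\delta_{10})\quad\text{in }\HH_3(Z_f,\Q).
\end{equation}
Let $\theta(\kappa_0)$ be its component in $H_+$. The classes $\nu\in\Lambda_{\Q}$ for which $\theta(\nu)$ is integral form a lattice $\Lambda$ of full rank. Choose $\kappa\in\kappa_0+\Lambda$ and $v_1$ as in Lemma~\ref{NL}, and replace $A_0$ by $A_0+\theta(\kappa-\kappa_0)$. By Lemma~\ref{milnor}(ii), equation \eqref{A0} still holds. The component of $A_0$ in $H_+$ is now $\theta(\kappa)$.

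As the $\delta_i$ are independent, there is a rational class in $\HH_3(Z_f,\Q)$ that has intersection number one with each of them. By averaging, we may take it to be $G$-invariant. Lift it to $H_-$ and let $A_1$ be a non-zero integral multiple of this lift. Then $\pi_*A_1\cdot\delta_i=n$ for all $i$, where $n$ is a non-zero integer. We choose the sign of $A_1$ so that
\[m:=-\epsilon n>0,\]
with $\epsilon$ as in Lemma~\ref{asymptotics}.

\subsubsection{Construction of the arc}
By \eqref{A0}, we have $\int_{\pi_*A_0}\eta_i=\tfrac52$ for all $i$. Using \eqref{tau} and Lemma~\ref{asymptotics}, condition (ii) of Proposition~\ref{hodge} becomes
\begin{equation}\label{logs}
5\log t+\tfrac52h_0(t)-m\log r_j+h_j(r_1,r_2,v)=0,\qquad j=1,2.
\end{equation}
Put $t=\xi^m$ and
\[k_j(r_1,r_2,v,\xi):=\tfrac1m\big(\tfrac52h_0(\xi^m)+h_j(r_1,r_2,v)\big).\]
Consider the three holomorphic equations
\begin{equation}\label{system}
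r_1=\xi^5\exp(k_1),\qquad r_2=\xi^5\exp(k_2),\qquad\varphi_{\kappa}(r_1,r_2,v)=0.
\end{equation}
They hold at the point $\xi=r_1=r_2=0$, $v=v_1$. We take as unknowns $r_1$, $r_2$ and the coordinate of $v$ given by Lemma~\ref{NL}, and keep the other coordinates of $v$ fixed. The Jacobian matrix at our point is then triangular with non-zero diagonal entries. By the implicit function theorem, \eqref{system} has a solution $(r_1(\xi),r_2(\xi),v(\xi))$ that is holomorphic near $\xi=0$.

Let $f(\xi)\in B$ be the corresponding quartic form, and set $t(\xi)=\xi^m$. For $\xi\neq0$, we have $r_1r_2\neq0$ by \eqref{system}, so $X_{f(\xi),t(\xi)}$ is smooth. For real $\xi>0$, we lift the solution to $\widetilde{P}$ by setting
\[\log r_j=5\log\xi+k_j.\]
Then \eqref{logs} holds, and $\int_{\kappa}\omega_{f(\xi)}=0$. By Proposition~\ref{hodge},
\[\gamma(\xi):=\gamma_{t(\xi)}(A_0,A_1)\]
is an integral Hodge class on $X_{f(\xi),t(\xi)}$.

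\subsubsection{Non-algebraicity}
The form $f_1:=f(0)$ satisfies $s_1=s_2=0$. Let $l$ be an odd integer. By \eqref{A0} and the independence of the $\delta_i$, the class $l\pi_*A_0$ is not an integral combination of the $\delta_i$. So by \eqref{kernel}, it has non-zero specialization in $\HH_3(Z_{f_1})$. Choose $\varepsilon$ so small that Remark~\ref{spec} and Proposition~\ref{obstruction} apply along the arc. Applying the proposition to $lA_0$ and $lA_1$, we obtain for all $\xi\in(0,\varepsilon)$ that
\begin{equation}\label{notalg}
\spe(l\gamma(\xi))\in\HH_4(X_{f_1,0})\text{ is not algebraic.}
\end{equation}

Let $\Delta$ be the disc $|\xi|<\varepsilon$. Consider the triples $(\xi,\Gamma_+,\Gamma_-)$, where $\xi\in\Delta$ and $\Gamma_{\pm}$ are effective $2$-cycles on $X_{f(\xi),t(\xi)}$. For fixed degrees, they form a closed analytic subset of the product of $\Delta$ with two Chow varieties of $\PP^5$. So in total there are countably many irreducible components, each proper over $\Delta$. The image of a component is either a point or all of $\Delta$. Let $\Xi\subset\Delta$ be the countable set of points that occur as such an image.

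Suppose that $\xi\in(0,\varepsilon)\setminus\Xi$ and $l\gamma(\xi)=[\Gamma_+]-[\Gamma_-]$. A component through $(\xi,\Gamma_+,\Gamma_-)$ surjects onto $\Delta$, so it contains a triple $(0,\Gamma'_+,\Gamma'_-)$. The homology class of the cycles in the total space of the family is constant along the component. Hence, $\spe(l\gamma(\xi))=[\Gamma'_+]-[\Gamma'_-]$, which contradicts \eqref{notalg}. This proves Theorem~\ref{main}.\qed

\subsection{Unramified cohomology}
For a smooth projective variety $X$ with $\CH_0(X)=\Z$, the group $Z^4(X)$ is finite and isomorphic to $\HH^3_{\nr}(X,\Q/\Z)$ \cite[Thm.~1.1]{CTV}. By the Merkurjev--Suslin theorem, the $2$-torsion subgroup of the latter is $\HH^3_{\nr}(X,\Z/2\Z)$. This applies to smooth quartic fourfolds, since they are Fano varieties.

\begin{corollary}\label{unramified}
There is a family of smooth quartic fourfolds with at least $69$ moduli whose very general member $X$ violates the integral Hodge conjecture and has $\HH^3_{\nr}(X,\Z/2\Z)\neq0$.
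\end{corollary}
\begin{proof}
Take a pair $(X_1,\gamma)$ as in Theorem~\ref{thmA}. The local deformation space of $X_1$ has dimension $90$, and the locus where $\gamma$ stays a Hodge class is defined by $h^{3,1}=21$ equations. Let $M$ be an irreducible component of this locus through $X_1$. If an odd multiple of $\gamma$ were algebraic at a very general point of $M$, then the Chow variety argument above would show that it is algebraic on $X_1$. So for very general $X$ in $M$, the class of $\gamma$ in $Z^4(X)$ has even order.
\end{proof}

\begin{remark}
On a very general quartic fourfold, the rational Hodge classes of degree four are the multiples of the square $h^2$ of the hyperplane class. The class $h^2$ is indivisible, because $\HH_4(X)\to\HH_4(\PP^5)$ is surjective. So $Z^4(X)=0$, and the group $\HH^3_{\nr}(X,\Z/2\Z)$ is not constant in the family of smooth quartic fourfolds.
\end{remark}

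\begin{remark}
The proof of Theorem~\ref{main} excludes a countable set of parameters which it does not determine. We do not know whether there is an example defined over a number field.
\end{remark}

\subsection{Quartics of higher dimension}
Theorem~\ref{thmB} follows by adding two variables at a time.

\begin{corollary}\label{higher}
For every $k\geq2$, there exist a smooth quartic hypersurface $X\subset\PP^{2k+1}$ and an integral Hodge class in $\HH^{2k}(X,\Z)$ no odd multiple of which is algebraic.
\end{corollary}
\begin{proof}
The case $k=2$ is Theorem~\ref{main}. Assume that $X=\{F(x)=0\}\subset\PP^{2k+1}$ and $\gamma$ have the required property. The quartic
\[X':=\{F(x)=u_1u_2(u_1^2+u_2^2)\}\subset\PP^{2k+3}\]
is smooth. Its hyperplane sections $u_1=0$ and $u_2=0$ are cones over $X$ with different vertices, and they meet transversally along $X$. Blowing up the vertices gives $\PP^1$-bundles $q_j\colon K_j\to X$ with maps $i_j\colon K_j\to X'$. The fibre product $K_1\times_{X'}K_2$ is transversal, and it is a section of both $q_1$ and $q_2$. Hence, $q_{2*}i_2^*i_{1*}q_1^*$ is the identity on $\HH^{2k}(X,\Z)$.

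Set $\gamma':=i_{1*}q_1^*\gamma\in\HH^{2k+2}(X',\Z)$. This is an integral Hodge class. If an odd multiple $l\gamma'$ were algebraic, then so would be $l\gamma=q_{2*}i_2^*(l\gamma')$, contrary to our assumption.
\end{proof}

\end{document}
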